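\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[unicode]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[A smooth negative vertex]{A smooth Lagrangian negative vertex and Morse theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a $C^\infty$ integrable system with three degrees of freedom that realizes the negative vertex of the SYZ picture. Its bifurcation diagram is a trivalent graph and its critical set is exactly a pair of pants. The monodromy comes from a jump in the Chern class of the levels of a circle action, and the singular fiber from a time-dependent Liouville flow. As a consequence, closed simple affine $3$-manifolds are bases of smooth Lagrangian fibrations, with no thickening of the discriminant.
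\end{abstract}

\maketitle

\section{Introduction}

Fibrations by Lagrangian tori arise in mechanics, as the level sets of integrable Hamiltonian systems, and in mirror symmetry, where the SYZ conjecture \cite{SYZ} predicts them on Calabi-Yau manifolds. In real dimension six, the expected topology was worked out by Gross \cite{Gross} and Ruan \cite{Ruan}. The critical values form a trivalent graph. Over its edges one sees focus-focus singularities. Its vertices are of two kinds, called \textit{positive} and \textit{negative} after the Euler characteristic of the fiber, and mirror symmetry exchanges the two.

The edges and the positive vertices are realized by smooth integrable systems, the latter by an example of Harvey and Lawson; see \cite{CB, CBM}. For the negative vertex Gross gave a topological model, and it has remained a problem whether a smooth Lagrangian one exists. In the problem list \cite[Section 2]{BMMT}, Zung asks for a description of the vertex fibers from the point of view of integrable systems.

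The known Lagrangian models give up smoothness. Ruan's fibrations \cite{Ruan} are only piecewise smooth. Joyce \cite{Joyce} argued that a \textit{special} Lagrangian fibration should in general fail to be smooth near a negative vertex, and that its discriminant should thicken to codimension one. Casta\~no-Bernard and Matessi \cite{CBM} built Lagrangian models with these two features and glued them into closed symplectic manifolds; see also \cite{AAK}. The result closest to ours is due to Evans and Mauri \cite{EM}. They obtained a trivalent discriminant by constructing a fibration on a contact hypersurface and extending it along a Liouville flow. The outcome is a stratified fibration, not a smooth map that is regular along the open part of the central fiber.

The purpose of this paper is to show that a smooth model does exist (Theorem~\ref{theorem/main}). Its critical set has codimension four, as in Gross's model. The regularity cannot be improved from $C^\infty$ to real-analytic.

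We compute the monodromy by a result of Martynchuk, Broer and Efstathiou \cite{MBE}, which builds on an index theorem of Takens. In a system with a circle action, monodromy is the jump of a Chern number across a critical level, so it can be found without knowing the singular fibers. We first build a manifold in which the Chern class of the levels jumps along a pair of pants, and we fiber only a surrounding hypersurface. This fixes the monodromy and leaves us free to design the central fiber. Like Evans and Mauri, we then extend by a Liouville flow. The new point is to choose a flow that has a single round handle outside the pair of pants, and to contract this handle faster and faster as time goes on. The integrals are then regular along the core of the handle and flat along the rest of the central fiber.

Section~\ref{sec/vertex} contains the statement. In Section~\ref{sec/Chern} we construct the manifold and the hypersurface and compute the monodromy. The extension is carried out in Section~\ref{sec/Morse}, and closed manifolds are treated in Section~\ref{sec/closed}. Section~\ref{sec/discussion} is a short discussion. A four-dimensional lemma is proved in the Appendix.

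\section{The negative vertex} \label{sec/vertex}

Let $B \subset \R^3$ be an open ball, up to a diffeomorphism, and let $\Delta \subset B$ consist of three \textit{legs} that run from the origin to the boundary.

\begin{definition} \label{def/negative}
A $T^3$-bundle over $B \setminus \Delta$ has \textit{negative monodromy} if, in some basis $(a_0,a_1,a_2)$ of $H_1(T^3)$, its monodromies around two of the legs are
$$
\begin{pmatrix} 1&1&0\\0&1&0\\0&0&1 \end{pmatrix}
\ \mbox{ and } \
\begin{pmatrix} 1&0&1\\0&1&0\\0&0&1 \end{pmatrix}.
$$
The monodromy around the third leg is then the inverse of their product.
\end{definition}

\begin{theorem} \textup{(Smooth negative vertex)} \label{theorem/main}
There exist a symplectic $6$-manifold $X$ and a proper $C^\infty$ map $F = (J,P_1,P_2) \colon X \to B$, with Poisson commuting components and connected fibers, such that the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
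\item The function $J$ generates a circle action. Its fixed set $S$ is a symplectic pair of pants, and $S$ is the critical set of $F$.
\item The set $\Delta = F(S)$ consists of three straight legs, and the torus bundle over $B \setminus \Delta$ has negative monodromy. Each fiber over $\Delta \setminus 0$ contains one critical circle, which is of non-degenerate focus-focus type.
\item The fiber $F^{-1}(0)$ is homeomorphic to $T^2 \times S^1$ with the circles over a theta graph $G \subset T^2$ collapsed. It meets $S$ in $G$, and the rest of it is a single regular orbit $\R^2 \times S^1$.
\item The map $F$ has a smooth Lagrangian section.
\end{enumerate}
\end{theorem}

\begin{remark} \textit{(The critical set)}
One can try to make a continuous fibration smooth by composing it with a map of the base that is flat along $\Delta$. This makes entire fibers critical. Property (i) excludes such a device: the flows of the integrals are transitive on the smooth part of every fiber.
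\end{remark}

\begin{remark} \textit{(Analytic systems)}
Theorem~\ref{theorem/main} fails in the real-analytic category. Indeed, $S$ would be an analytic surface and $(P_1,P_2)|_S$ an analytic map of generic rank one. At each point of $G$, the complexified germ of this map takes values in a unique irreducible curve germ at $0 \in \mathbb C^2$. This curve germ is locally constant along the connected set $G$, so it contains the germ of $\Delta$. But the real points of an irreducible curve germ form at most two half-branches.
\end{remark}

\section{Chern classes and monodromy} \label{sec/Chern}

Our conventions are $\iota_{X_f}\omega = -df$ for Hamiltonian fields and $\iota_Z \omega = \lambda$ for the Liouville field of a primitive $\lambda$ of $\omega$.

\subsection{A pair of pants}
Tile the plane by regular hexagons with unit sides, one of them centered at $0$ and having a vertex at $(1,0)$. Let $T^2$ be the quotient by the translations of the tiling. The edges project to a theta graph $G_0 \subset T^2$. This graph contains three closed zigzags, which run in the unit directions $c_1,c_2,c_3$ with angles $\pi/6$, $5\pi/6$, $3\pi/2$. Let $\gamma_i$ be the closed geodesic through the midpoints of the edges of the $i$th zigzag. The classes of the $\gamma_i$ add up to zero, and any two of them form a basis of $H_1(T^2)$. Let $U \subset U' \subset T^2$ be the closed discs about $0$ of radii $r_0 = 1/8$ and $1/4$.

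We work on $V = T^*T^2$ with coordinates $(\theta,p)$ and the form $\omega = dp \wedge d\theta$. For a given $i$, we write $\theta_\perp$ for the signed distance from $\gamma_i$, and $p_\parallel = p \cdot c_i$ and $p_\perp$ for the corresponding components of $p$.

\begin{lemma} \label{lemma/pants}
There exist a primitive $\lambda$ of $\omega$ with Liouville field $Z$, a properly embedded symplectic pair of pants $S \subset V$, a function $h \ge 0$ on a tube $\{h<h_0\}$ about $S = \{h=0\}$, and constants $\varepsilon, R_0>0$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The form $\lambda - p\,d\theta$ is exact, and the tube is disjoint from $T^*U'$. The flow of $h$ is an action of $\R/2\pi\Z$ that preserves $\lambda$ and is free outside $S$.
\item For $|p| \ge R_0$, we have $|Z(p) - p| \le |p|/10$, and $S$ consists of the three \textup{ends} $\{\theta_\perp = p_\perp = 0, \ p_\parallel > 0\}$. Near the ends, $h = (\theta_\perp^2+p_\perp^2)/2$.
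\item Over $U$, we have $Z = (1+\varepsilon)\, p\,\partial_p - \varepsilon\, \theta\,\partial_\theta$.
\item There is a compact $Z$-invariant set $L_0$ such that, with $G = L_0 \cap S$, the pair $(L_0,G)$ is homeomorphic to $(T^2,G_0)$. Forward trajectories in $L_0 \setminus G$ tend to $(0,0)$, and those outside $L_0$ tend to infinity.
\end{enumerate}
\end{lemma}
\begin{proof}
The construction is given in Appendix~\ref{appendix/pants}.
\end{proof}

We may shrink $h_0$, and we assume that $h_0<1/8$.

\subsection{The jump of the Chern class}
Let $(J,\varphi) \in \R \times \R/2\pi\Z$ be coordinates on $T^*S^1$, and consider the part of $V \times T^*S^1$ where $|J|$ is small. Remove the set $\{J+h<0\}$, and collapse the orbits of the flow of $J+h$ on $\{J+h = 0\}$. This flow is a free circle action, so the resulting symplectic cut $W$ is a smooth symplectic manifold \cite{Lerman}.

Since $\lambda$ is invariant, $Z(h) = \lambda(X_h) = h$. The form $\lambda + J\,d\varphi$ is therefore invariant under the flow of $J+h$ and takes the value $J+h$ on its generator. Hence it descends to a smooth primitive of the symplectic form on $W$. Its Liouville field is $Z + J\partial_J$, which we denote by $Z$ again.

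The function $J$ generates a circle action on $W$. The fixed set is a copy of $S$ in the level $J=0$, and the action is free elsewhere. This level is $V \times S^1$ with the circles over $S$ collapsed. Near an end, put $z = p_\perp + i\theta_\perp$. Then
$$
u = \sqrt{2(J+h)}\, e^{i\varphi} \ \mbox{ and } \ w = z e^{-i\varphi}
$$
are Darboux coordinates normal to $S$, and
\begin{equation} \label{eq/uw}
J = \tfrac12 (|u|^2 - |w|^2), \qquad uw = |u|\, z.
\end{equation}

Let $(V_j,\omega_j)$ be the reduced space $J^{-1}(j)/S^1$. For $j>0$ it is $(V,\omega)$, and the circle bundle over it is trivial. The negative levels are as follows.

\begin{lemma} \label{lemma/jump}
There is a smooth family of diffeomorphisms $\kappa_j \colon V \to V_j$, $j<0$, which are radial in the tube and equal to the identity outside $\{h<h_0/2\}$, such that
$$
\kappa_j^*\,\omega_j = \omega + |j|\, \tau.
$$
Here $\tau$ is a fixed closed $2$-form supported in the tube. Near the ends, it is a form in the variables $(\theta_\perp,p_\perp)$.
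\end{lemma}
\begin{proof}
By the equivariant symplectic neighbourhood theorem, the tube is a disc bundle with $\omega = \omega|_S + d(hA)$. Here $A$ is a connection form, equal to $d \arg z$ near the ends. Let $\chi(h)$ be equal to $1$ near $0$ and to $0$ for $h \ge h_0/2$. The map $\kappa_j$ moves points along the radii and replaces $h$ by $h+|j|\chi(h)$. This gives the formula with $\tau = d(\chi(h)A)$. Near $S$, the form $\tau$ is the curvature of $A$, so it is smooth.
\end{proof}

The integral of $\tau$ over a normal disc is $-2\pi$. By the Duistermaat-Heckman formula, the Chern class of the level thus jumps by the dual class of $S$ as $j$ passes $0$. This is the analogue of Takens's index theorem \cite{MBE} for a critical surface.

\subsection{A fibration on a hypersurface}
Invariant functions on $W$ commute with $J$, and they commute with each other if they do so on every reduced space. We can therefore build a fibration level by level. The use of Moser's method on the reduced spaces follows \cite{AAK}.

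\begin{lemma} \label{lemma/hypersurface}
There exist compact domains $\overline B \subset \R \times \R^2$ and $\overline X \subset W$ with smooth boundaries, and a smooth invariant map $F_0 = (J,P_0)$, defined near $N = \partial \overline X$, with Poisson commuting components and $N = F_0^{-1}(\partial \overline B)$. They have the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The fields $j\partial_j + \alpha P\partial_P$, $\alpha>0$, point outward along $\partial \overline B$. The graph $G$ lies in the interior of $\overline X$.
\item The critical points of $F_0$ are the points of $S$, and near them $F_0 = (J,p_\parallel,\Re uw)$. In $N$ they form one circle over each of three points $(0,Rc_i)$. The other fibers in $N$ are $3$-tori.
\item Over $U$, we have $F_0 = (J,p)$ and $\overline X = \{(J,p) \in \overline B\}$.
\item The field $Z$ points outward along $N$. Over $U$, so does every field $Z'$ with $Z'(J) = J$ and $|Z'(p) - \alpha p| \le |p|/10$ for some $\alpha \ge 1$. Its normal component has a positive lower bound independent of $Z'$.
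\end{enumerate}
\end{lemma}

\begin{proof}
Fix a large $R$ and then a small $\delta>0$. We define $P_0$ on the part of $\{|p| \le 3R, \ |J| \le 2\delta\}$ where $|p| \ge R/2$ or $|J| \ge 3\delta/4$.

{\bfseries A first approximation.}
Let $k$ be a smooth non-decreasing function with $k(x) = x$ near $0$ and $k(x) = 1$ for $x \ge \sqrt\delta$. Near the ends, put
$$
P' = (p_\parallel, \ k(|u|)\, p_\perp).
$$
This equals $p$ for $j \ge \delta/2$ and outside $\{h<h_0/2\}$, and we put $P'=p$ on both of these sets. For $j \le -\delta/2$ we use $P' = p \circ \kappa_j^{-1}$ instead. For $-\delta/2 \le j \le -\delta/4$ we interpolate between the two definitions, with coefficients depending on $j$.

In the tube about an end, $P'_\perp = m(j,h) \cos(\arg z)$ with $\partial m/\partial h>0$. Near $uw=0$ it is $\Re uw$ times a positive smooth function, by \eqref{eq/uw}, and near $S$ it equals $\Re uw$. Hence $(J,P')$ is smooth and has no critical points outside $S$. On each reduced $(\theta_\perp,p_\perp)$-cylinder, the levels of $P'_\perp$ are circles.

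The components of $P'$ commute for $|p| \ge R/2$, since $P'_\perp$ is invariant under the translations generated by $p_\parallel$. They also commute for $j \ge \delta/2$. It remains to correct them for $j \le -3\delta/4$.

{\bfseries The negative levels.}
The form $\tau$ vanishes on a torus $\{p = \mathrm{const}\}$ between two ends, so $\tau = d\beta$. For $|p| \ge R/3$, we can choose $\beta$ to be $T^2$-invariant outside the three half-strips $\{|p_\perp|<1,\ p_\parallel>0\}$, and invariant under the translations along $c_i$ in the $i$th half-strip. Indeed, if $\iota_Y\tau = 0$ for a translation field $Y$, then averaging along $Y$ changes $\beta$ by the differential of a function. We patch these functions with a partition of unity in $p$.

For small $t$, let $\psi_t$ be the Moser isotopy defined by $\beta$, so that $\psi_t^*(\omega+t\tau) = \omega$. In the region just considered, $\beta(Y)$ is locally constant for each of the above translation fields $Y$. Hence $\psi_t$ shifts $p$ by a constant outside the half-strips. Near the $i$th half-strip, it shifts $p_\parallel$ by a constant and commutes with the translations along $c_i$.

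Choose $\nu(j)$ with $\nu = 0$ for $j \ge -\delta/2$ and $\nu = |j|$ for $j \le -3\delta/4$, such that $\nu$ and $j\nu'$ are $O(\delta)$. On $V_j$ put
$$
P'' = P' \circ \kappa_j \circ \psi_{\nu(j)}^{-1} \circ \kappa_j^{-1},
$$
and put $P''=P'$ where $\nu=0$. For $|p| \ge R/2$ the components still commute, by the properties of $\psi_t$. For $j \le -3\delta/4$ we have $P'' \circ \kappa_j = p \circ \psi_{|j|}^{-1}$, and they commute by Lemma~\ref{lemma/jump}.

Over $U'$ the isotopy $\psi_t$ is Hamiltonian, because $\tau = 0$ there. Cutting off its Hamiltonian, we get a symplectic isotopy $\eta_t$, supported over $U'$, that agrees with $\psi_t$ over $U$ for small $t$. We put $P_0 = P'' \circ \eta_{\nu(j)}$. Its components commute, and $P_0 = p$ over $U$.

{\bfseries The hypersurface.}
Take the triangle $\{p \cdot c_i \le R,\ i=1,2,3\}$ and round its corners. Let $n$ be the function on $\R^2$ that is homogeneous of degree one and equals $1$ on its boundary. The angle between $\nabla n(p)$ and $p$ is at most $\pi/3$. Hence
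\begin{equation} \label{eq/cone}
dn_p(q) \ge \tfrac25\, |\nabla n(p)|\,|p| \quad \mbox{if } \ |q - \alpha p| \le |p|/10, \ \alpha \ge 1.
\end{equation}
Let $\overline B = \{\mu(|j|/\delta, n(P)) \le 1\}$. Here $\mu$ is the maximum of two numbers, smoothed near $(1,1)$ so that it stays non-decreasing in each. Then $N = F_0^{-1}(\partial \overline B)$ bounds a compact domain $\overline X$, and (a)--(c) hold.

Since $Z(J) = J$, for (d) we need $Z(n \circ P_0)>0$ where $n \circ P_0$ is close to $1$. This also shows that $N$ is smooth. Outside the tube, $P_0 = p + O(\delta)$ and $Z(P_0) = Z(p)+O(\delta)$. In the tube, $n \circ P_0 = (p_\parallel + C\nu(J))/R$ for a constant $C$. In both cases the claim follows from Lemma~\ref{lemma/pants}(b) and \eqref{eq/cone}. The statement about $Z'$ follows from (c) and \eqref{eq/cone}.
\end{proof}

To compute the monodromy we use the following result. Consider a proper integrable system with two degrees of freedom and a circle action that is free outside isolated fixed points. Its monodromy along the boundary of a disc adds $m$ orbits to a complementary cycle, where $m$ is a Chern number. Each fixed point over the disc with weights $(1,-1)$ contributes $1$ to $m$, and each with weights $(1,1)$ contributes $-1$; see \cite[Sections 2--4]{MBE} and \cite{EfM}.

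\begin{lemma} \label{lemma/monodromy}
The monodromy of $F_0 \colon N \to \partial \overline B$ around its three critical values is that of Definition~\ref{def/negative}.
\end{lemma}
\begin{proof}
The class $a_0$ of an orbit is invariant. The identifications of the spaces $V_j$ with $V$ identify $H_1(T^3)/\Z a_0$ with $H_1(T^2)$ on all regular fibers. Hence the $i$th monodromy has the form $a \mapsto a + m_i(a)\,a_0$, where $m_i$ is a linear function on $H_1(T^2)$.

Near the $i$th singular fiber the flow of $p_\parallel$ is periodic, so $m_i(\gamma_i) = 0$. Reduction by this flow leaves the system $(J,P'_\perp)$. By \eqref{eq/uw}, it has one fixed point, with weights $(1,-1)$. Thus $m_i(a) = \pm\, a \cdot \gamma_i$. Since $\gamma_1,\gamma_2$ is a basis of $H_1(T^2)$, the functions $m_1,m_2$ form a basis of the dual lattice. We take $a_1,a_2$ dual to them.
\end{proof}

\section{Morse theory approach to smoothness} \label{sec/Morse}

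By Lemma~\ref{lemma/pants}, the field $Z$ presents $\overline X$ as a neighbourhood of $G$ with one round Weinstein handle attached \cite{Weinstein}. The critical circle of this handle is $\{\theta = 0,\ p=0,\ J=0\}$. Near it, $Z$ preserves the fibration $(J,p)$, and this remains true if we change the rate $\varepsilon$. We now let this rate tend to infinity.

Let $\chi \colon \R \to [0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Fix $s_0 > \max(1,1/\varepsilon)$. For $s \ge 0$ and $r \le r_0$, put
$$
b(s,r) = \frac1{10} \int_0^{\log(r_0/r)} \chi(x)\, \chi\big(\log(s+s_0) - x\big)\, dx,
$$
and put $b=0$ for $r \ge r_0$. Then $|r\,\partial_r b| \le 1/10$, and $b$ does not depend on $r$ for $r \le r_s = r_0/(s+s_0)$. Define
$$
Z_s = Z + X_{H_s}, \ \mbox{ where } \ H_s = -\,b(s,|\theta|)\; p \cdot \theta.
$$
These are Liouville fields that differ from $Z$ only over $U$. They point outward along $N$ by Lemma~\ref{lemma/hypersurface}(d). Their flow $\Phi_s$ from time $0$ to time $s$ multiplies both the symplectic form and $J$ by $e^s$.

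Over $U$ we have $\dot\theta = -(\varepsilon+b)\,\theta$. A trajectory that comes over $U$ therefore stays there, and $|\theta|$ decays at least like $e^{-\varepsilon s}$. Once it lies in the set $M_s = \{|\theta|<r_s\}$, it does so at all later times, by the choice of $s_0$. In $M_s$,
\begin{equation} \label{eq/linear}
\dot J = J, \qquad \dot p = \alpha(s)\, p, \qquad \mbox{where } \ \alpha(s) = 1+\varepsilon+b(s,0).
\end{equation}
Put $E(s) = \int_0^s \alpha$ and $\Psi_s(j,P) = (e^s j,\, e^{E(s)}P)$. Since $b(s,0)$ grows like $\frac1{10}\log s$, we have
\begin{equation} \label{eq/superlinear}
E(s)/s \to \infty \ \mbox{ as } \ s \to \infty.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{theorem/main}]
We follow the trajectory $\Phi_s(y)$ of a point $y \in \overline X$ for as long as it stays in $\overline X$, and we define
\begin{equation} \label{eq/F}
F(y) = \begin{cases}
\Psi_s^{-1}\big(F_0(\Phi_s(y))\big) & \mbox{if } \Phi_s(y) \in N,\\
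\Psi_s^{-1}\big((J,p)(\Phi_s(y))\big) & \mbox{if } \Phi_s(y) \in M_s,\\
0 & \mbox{if } y \in G.
\end{cases}
\end{equation}
By \eqref{eq/linear}, the second expression does not depend on $s$. By Lemma~\ref{lemma/hypersurface}(c), it agrees with the first when both apply.

Every point is covered. If $J(y) \ne 0$, the trajectory reaches $N$. If $J(y)=0$ and $y \notin G$, then by Lemma~\ref{lemma/pants}(d) it reaches $N$ or comes over $U$, and in the latter case it reaches $N$ or $M_s$. The first two cases in \eqref{eq/F} hold on open sets, and the exit time is smooth by transversality. Hence $F$ is smooth outside $G$. Its first component is $J$, and we write $F = (J,P)$.

{\bfseries Smoothness along $G$.}
For $y \notin G$, let $T = T(y)$ be the first time at which $\Phi_s(y)$ lies in $N$ or in $\{|\theta| \le r_s/2\}$. The set $G$ is compact and invariant, and $Z_s = Z$ near it. By Gronwall's inequality,
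\begin{equation} \label{eq/time}
T(y) \ge c \log \big(1/\mathrm{dist}(y,G)\big) - C
\end{equation}
for some constants $c,C>0$.

Before time $T$, the trajectory spends a time at most $\varepsilon^{-1}\log(2(T+s_0))$ over $U$. The first derivatives of $Z_s$ are $O(\log(s+s_0))$ over $U$ and are bounded elsewhere. Hence the linearized flow along the trajectory, between any two times in $[0,T]$, has norm at most $e^{C(T+1)}$.

The higher derivatives of $\Phi_s$ solve the same linear equation with forcing terms. These terms are polynomials in the lower derivatives of $\Phi_s$ and in the derivatives of $Z_s$, and the latter grow at most polynomially in $s$. By induction, the derivatives of $\Phi_s(y)$ in $(s,y)$ of order at most $k$ are bounded by $e^{C_k(T+1)}$ for $s \le T$. If $\Phi_T(y) \in N$, the derivatives of the exit time obey bounds of the same form, because the transversality to $N$ is uniform in $s$.

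Differentiating \eqref{eq/F} and enlarging $C_k$, we get
$$
|D^kP(y)| \le e^{C_k(T+1) - E(T)}, \qquad k \ge 0.
$$
By \eqref{eq/superlinear} and \eqref{eq/time}, the right-hand side tends to zero faster than any power of $\mathrm{dist}(y,G)$. Thus $P$ is smooth on $\overline X$ and flat along $G$.

{\bfseries The fibers over $\overline B \setminus 0$.}
Let $L$ be the set of points that never reach $N$. By transversality, the maps
$$
(s,x) \mapsto \Phi_s^{-1}(x) \ \mbox{ and } \ (s,f) \mapsto \Psi_s^{-1}(f)
$$
are diffeomorphisms $[0,\infty) \times N \to \overline X \setminus L$ and $[0,\infty) \times \partial \overline B \to \overline B \setminus 0$. They turn $F$ into $\mathrm{id} \times F_0|_N$. Since $\Phi_s$ is conformally symplectic, the regular fibers are Lagrangian tori. They fill a dense set, so the components of $F$ commute.

The surface $S$ is invariant under $\Phi_s$. Hence the critical set of $F$ in $\overline X \setminus L$ is $S \setminus G$, and the critical values form the segments from $0$ to the points $(0,Rc_i)$. The monodromy is negative by Lemma~\ref{lemma/monodromy}. The type of a rank-one critical point is determined by the restriction of the system to a level of the regular integral $s$. The map $\Phi_s$ identifies this restriction with $F_0|_N$, up to a scaling of the symplectic form. By Lemma~\ref{lemma/hypersurface}(b), the critical circles are non-degenerate of focus-focus type.

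{\bfseries The central fiber.}
A trajectory in $M_s$ stays in $\overline X$ for all time exactly when $J=0$ and $p=0$. Hence $F^{-1}(0) = L$, and $L$ is the part of $J^{-1}(0)$ that lies over $L_0$. This gives the topology stated in (iii). Near a point of $L \setminus G$, the second line of \eqref{eq/F} shows that $F$ is a submersion. The set $L \setminus G \cong \R^2 \times S^1$ is connected, so it is a single orbit. Along $G$ we have $dF = 0$.

Finally, $\{\theta = 0,\ \varphi = 0\}$ is a Lagrangian section, by \eqref{eq/F} with $s=0$. We let $X$ and $B$ be the interiors of $\overline X$ and $\overline B$. The map $F \colon X \to B$ is proper, since $F^{-1}(\partial \overline B) = N$.
\end{proof}

\section{Closed manifolds} \label{sec/closed}

We first identify the affine structure on the base. Let $\mathcal C$ be the standard affine negative vertex with legs $\R_{\ge 0}\,c_i$. It consists of the half-spaces $j \ge 0$ and $j \le 0$ of $\R \times \R^2$. They are glued along the three sectors between the legs by shears that produce the monodromy of Lemma~\ref{lemma/monodromy}.

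\begin{lemma} \label{lemma/affine}
The action coordinates of $F$ identify $B$ with a neighbourhood of the vertex of $\mathcal C$.
\end{lemma}
\begin{proof}
The actions are the periods of $\lambda + J\,d\varphi$. The flow $\Phi_s$ multiplies this form by $e^s$ up to an exact form, so it multiplies the actions by $e^s$. It thus suffices to examine $\partial \overline B$.

For $j>0$, write the actions as $(j,I)$ with $I \in H^1(T^2;\R) = \R^2$. As $j \to 0$, the vector $I$ tends to $p$ between the ends. Near an end it tends to $(R,\overline p_\perp)$, where $\overline p_\perp$ is the mean of $p_\perp$ with respect to $d\theta_\perp$ along the level curve of $P'_\perp$. This mean increases with $P'_\perp$ and vanishes on the singular fiber. The limits therefore trace the boundary of the rounded triangle once, with the singular fibers at the points $Rc_i$.

It follows that $I/j$ is a proper local diffeomorphism from the upper half of $\partial \overline B$ to $\R^2$, hence a diffeomorphism. The same holds for $j<0$, with the same limits. The gluing is given by Lemma~\ref{lemma/monodromy}.
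\end{proof}

Now let $(\mathcal B,\Delta)$ be a closed \textit{simple} integral affine $3$-manifold with singularities, in the sense of \cite{CBM}. Thus $\Delta$ is a trivalent graph, and the affine structure has standard models along the edges and at the positive and negative vertices. The edges at a negative vertex lie in a plane and may be slid inside it. We slide them so that each negative vertex has a neighbourhood isomorphic to one in $\mathcal C$. Put $\mathcal B_0 = \mathcal B \setminus \Delta$, and let $\Lambda \subset T^*\mathcal B_0$ be the lattice of integral covectors.

We use two results from \cite{CB} and \cite[Section 4]{CBM}. The second extends V\~u Ng\d{o}c's classification of focus-focus singularities \cite{VuNgoc}.
\begin{enumerate}[label=(\Alph*)]
\item Outside arbitrarily small neighbourhoods of the negative vertices, the bundle $T^*\mathcal B_0/\Lambda$ and its zero section extend to a smooth proper Lagrangian fibration with a Lagrangian section. Each fiber over an edge contains one non-degenerate focus-focus circle. The singularities over the positive vertices are of Harvey-Lawson type.
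\item Near a fiber with one non-degenerate focus-focus circle, there are coordinates $x$ on the base in which the actions are
$$
\tfrac1{2\pi}\Re(\zeta - \zeta\log \zeta) + H(x), \quad x_2, \quad x_3, \qquad \zeta = x_1+ix_2,
$$
with $H$ smooth. Every smooth $H$ occurs. It determines the fibration near this fiber, together with a Lagrangian section, up to isomorphism.
\end{enumerate}

\begin{theorem} \textup{(Smooth compactification)} \label{theorem/closed}
For a suitable smooth structure on $\mathcal B$, the bundle $T^*\mathcal B_0/\Lambda$ extends to a $C^\infty$ Lagrangian fibration of a closed symplectic $6$-manifold over $\mathcal B$. Its set of critical values is $\Delta$, and its critical set has codimension four.
\end{theorem}
\begin{proof}
We follow the gluing of \cite{CBM}. After a scaling of the symplectic form, Lemma~\ref{lemma/affine} places a copy of $F$ over a neighbourhood of each negative vertex. Its Lagrangian section identifies its regular part with the corresponding part of $T^*\mathcal B_0/\Lambda$. We apply (A) outside smaller neighbourhoods.

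On each leg, choose a short segment over which both fibrations are defined. By (B), they are given there by functions $H_0$ and $H_1$, for the same choice of actions. These functions agree on the leg $\zeta = 0$, since both describe its position in the affine structure. Let $H$ pass from $H_0$ to $H_1$ by means of a cut-off in $x_3$. Near the leg, the first action is strictly increasing in $x_1$. Hence the actions identify the base of the fibration defined by $H$ with a neighbourhood of the segment in $\mathcal B$.

By (B), this fibration agrees with the two given ones, sections included, near the ends of the segment. We glue all the pieces to $T^*\mathcal B_0/\Lambda$ by means of their sections.
\end{proof}

\section{Discussion} \label{sec/discussion}

We have shown that neither the loss of smoothness nor the thickening of the discriminant at a negative vertex is forced by symplectic geometry. The Chern class argument fixes the monodromy before the central fiber exists. That fiber then consists of one regular orbit and a graph of equilibria, along which two of the three integrals are flat. Our graph is a theta graph, whereas Gross uses a figure eight; the two differ by the contraction of an edge.

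Theorem~\ref{theorem/closed} applies, in particular, to the affine structures on $S^3$ that are associated with the quintic threefold and its mirror in \cite{CBM}. We do not prove that the resulting manifold is symplectomorphic to a projective quintic. Nor do we address the special Lagrangian condition, to which Joyce's arguments \cite{Joyce} refer.

\appendix

\section{Construction of the pair of pants} \label{appendix/pants}

Here we prove Lemma~\ref{lemma/pants}. Near an edge of $G_0$ we use orthonormal coordinates $(x,y)$ in which the edge is $\{0 \le x \le 1,\ y=0\}$.

{\bfseries A vector field on the torus.}
For small $\varepsilon$, there is a vector field $\xi$ on $T^2$ with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item Near each vertex $a$, we have $\xi = (\theta - a)/2$. Near each edge, $\xi = (f(x),y/2)$, where $f$ vanishes only at $0,\frac12,1$ and points toward $\frac12$.
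\item On $U'$, we have $\xi = -\varepsilon\theta$. In the open hexagon minus $0$, the function $|\theta|$ strictly decreases along $\xi$.
\item For all $v$, we have $v \cdot D\xi\, v \le \frac23 |v|^2$.
\end{enumerate}
Indeed, a partition of unity gives a field $\xi^0$ that satisfies (1) and (2) with the rates $1/2$ and $\varepsilon$ replaced by $1$. Put
$$
\xi = \varepsilon\xi^0 + (\tfrac12 - \varepsilon)\big(\chi_1\,(\theta - a) + (1-\chi_1)\,\chi_2(y)\, y\,\partial_y\big).
$$
Here $\chi_1$ is a cut-off at the vertices that depends only on $x$ near each edge, and $\chi_2$ is a cut-off at the edges with much thinner support. Both are chosen to vary slowly on a logarithmic scale, so that $|\theta - a|\,|d\chi_1|$ and $|y\chi_2'|$ are small. The symmetric part of the derivative of the bracket is then at most $1$ plus a small error, which gives (3).

{\bfseries A Liouville field.}
Write $\xi = \xi_1+\xi_2$, where $\xi_2$ is supported in $U'$, equals $\xi$ on $U$, and is $O(\varepsilon)$ in $C^1$. Let $\chi_3$ be a fixed cut-off, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a small $\rho>0$, put
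$$
Z_0 = p\,\partial_p + X_H, \qquad H = \chi_3(|p|/\rho)\; p \cdot \xi_1 + p \cdot \xi_2.
$$
By (3), we have $Z_0(|p|) \ge |p|/3$, so trajectories outside the zero section tend to infinity. On the zero section $Z_0 = \xi$, so trajectories outside $G_0$ tend to $0$. Property (c) holds.

Near a vertex, $Z_0$ is the radial Liouville field of $\R^4$. Near an edge, its Liouville form is invariant under the rotation generated by $(y^2+p_y^2)/2$. The \textit{edge plane} $\{y = p_y = 0\}$ is invariant.

{\bfseries A singular surface.}
Center the coordinates at the vertex whose edges have the directions $0$, $2\pi/3$, $4\pi/3$. Choose a function $\vartheta(t)$ that vanishes near $t=0$ and satisfies
$$
\vartheta(t+\pi) = \vartheta(t)+\pi/3, \qquad 0 \le \vartheta'<1.
$$
Let $e(t)$ be the unit vector with angle $\vartheta(t)$, and consider the closed curve
$$
K(t) = (\theta,p) = \big(\cos t \; e(t),\ \sin t \; e(t)\big), \qquad t \in \R/3\pi\Z,
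$$
in $S^3$. It meets $\{p=0\}$ at $t = 0,\pi,2\pi$, in the directions of the three edges.

Put $z_k = \theta_k+ip_k$ and $\zeta_\pm = z_1 \pm iz_2$. Up to a constant factor, $\zeta_\pm$ are unitary coordinates, and $\zeta_\pm = e^{i(t \pm \vartheta)}$ on $K$. For $0 \le \sigma \le 1$, let $K_\sigma$ be the radial projection to $S^3$ of the curve
$$
(\zeta_+,\zeta_-) = \big(\sigma e^{i(t+\vartheta)},\ e^{i(t-\vartheta)}\big).
$$
These curves are embedded, because $t - \vartheta$ increases monotonically by $2\pi$. They are transverse to the contact structure, because $\sigma^2(1+\vartheta')+(1-\vartheta')>0$. They join $K$ to the Hopf circle in the plane $\Pi = \{\zeta_+=0\}$. At the other vertex we use the image of $K$ under $(\theta,p) \mapsto (-\theta,p)$.

Let $S_0$ consist of the two vertices, the $Z_0$-trajectories that leave them along the cones over these curves, and the three lines $\{x=\frac12,\ y=p_y=0\}$. The ray through $K(t)$ lies in the plane $\{\theta,p \in \R e(t)\}$. Over the disc where $\xi$ is linear, all these planes are invariant and carry the same flow.

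For $t$ near $\pi\Z$, this plane is an edge plane. For the other values of $t$, the trajectory reaches $|p| = 2\rho$ within a distance $O(\rho)$ of the vertex, and from then on $\theta$ is constant. Outside two small discs, $S_0$ is therefore the union of the edge planes. So $S_0$ is a properly embedded invariant surface, smooth and symplectic except at the vertices. It meets the zero section in $G_0$.

{\bfseries Smoothing the vertices.}
The isotopy $K_\sigma$ extends to a contact isotopy of $S^3$ \cite[Section 2.6]{Geiges}. Where $\vartheta$ is constant, $K_\sigma$ is an arc of a Hopf circle that moves by a path of unitary maps. Only the $1$-jet of the contact Hamiltonian along $K_\sigma$ is prescribed. We may thus take the extension to be unitary near the three points $t=0,\pi,2\pi$.

Let $g$ be the time-one map of the corresponding homogeneous Hamiltonian isotopy of $\R^4 \setminus 0$. Cutting off the Hamiltonian near $0$, we get a symplectomorphism $\tilde g$ of $\R^4$ that equals $g$ outside a tiny ball. The homeomorphism $\tilde g g^{-1}$ is the identity outside a tiny ball. It takes the cone over $K$ to the smooth surface $\tilde g(\Pi)$, and the radial flow to the flow of the smooth Liouville field $\tilde g_*Z_0$. We apply it at both vertices and call the resulting surface $S$. The image $L_0$ of the zero section satisfies (d).

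Near a vertex, let $h$ be the Hamiltonian of the rotation about $\Pi$, transported by $\tilde g$. Since $g$ is unitary near the three rays, $h$ agrees with $(y^2+p_y^2)/2$ along the edges. This defines a rotation about $S$ near $G$ that preserves the Liouville form. The Liouville flow extends it to a neighbourhood of all of $S$.

{\bfseries Straightening the ends.}
For $|p| \ge 2\rho$, the surface $S$ is the cone over a link in the unit cotangent bundle. Along $K$, the angle of $p$ stays in the three disjoint intervals
$$
[0,\pi/3], \qquad [2\pi/3,\pi], \qquad [4\pi/3,5\pi/3],
$$
whose midpoints are the angles of the $c_i$. The same holds at the other vertex. Hence the link has three components, one for each zigzag. Since $S$ retracts to $G$, it is a pair of pants.

Along an edge, $p$ is the unit tangent vector of the zigzag. Near a vertex $a$, the $i$th component has the form
$$
\theta = a + r\,e(r), \qquad p = e(r),
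$$
where now $e(r)$ is a unit vector within $\pi/6$ of $c_i$, locally constant outside a small interval. Every such curve is embedded and transverse, since $p \cdot d\theta = dr$.

We deform it in three steps. First we change $e(r)$, within this class, so that $|r\,e'(r)|<1$. Then
$$
c_i \cdot \theta'(r) \ge \cos(\pi/6) - \sin(\pi/6)>0.
$$
Next we turn $p$ linearly to $c_i$. Finally we slide $\theta$ orthogonally onto $\gamma_i$. In the last two steps the curve is a graph over $\gamma_i$ and $p \cdot d\theta>0$. The three components stay disjoint, because the angles of $p$ stay in disjoint intervals. They also stay away from $U'$.

Extend this transverse isotopy to a contact isotopy supported away from $U'$. Lift it to a homogeneous Hamiltonian isotopy of $V$, and cut it off near $L_0$. We transport the Liouville form, $S$ and $h$ by its time-one map. For $|p| \ge R_1$, with $R_1$ large, the surface now consists of the three ends, and the Liouville field is $p\,\partial_p + X_{p \cdot \xi_2}$.

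{\bfseries The tube about the ends.}
By the relative symplectic neighbourhood theorem, we can change the rotation about $S$ in $\{|p|>R_1\}$ so that $h = (\theta_\perp^2+p_\perp^2)/2$ for $|p| \ge R_1+1$. Let $\overline\lambda$ be the average of the current Liouville form $\lambda$ under the new rotation. The two forms agree at the points of $S$, because the Liouville field is tangent to $S$. By the fiberwise Poincar\'e lemma, $\overline\lambda - \lambda = dk$ with $k = O(h)$, and $k=0$ where the rotation was not changed. Far out on the ends, $k = -\theta_\perp p_\perp/2$.

We replace $\lambda$ by $\lambda + d(\chi_3(h/h_0)\,k)$. The new form is invariant on $\{h<h_0\}$. Its Liouville field $Z$ differs from the old one by $O(\sqrt{h_0})$, and only where $|p| \ge R_1$. For small $\varepsilon$ and $h_0$, we thus have $|Z(p)-p| \le |p|/10$ in this region. Properties (a) and (b) follow, and (c) and (d) are unaffected. \hfill $\square$

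\begin{thebibliography}{99}

\bibitem{AAK} M. Abouzaid, D. Auroux, and L. Katzarkov, \emph{Lagrangian fibrations on blowups of toric varieties and mirror symmetry for hypersurfaces}, Publ. Math. IH\'ES \textbf{123} (2016), 199--282.

\bibitem{BMMT} A. Bolsinov, V.S. Matveev, E. Miranda, and S. Tabachnikov, \emph{Open problems, questions and challenges in finite-dimensional integrable systems}, Phil. Trans. R. Soc. A \textbf{376} (2018), 20170430; arXiv:1804.03737.

\bibitem{CB} R. Casta\~no-Bernard, \emph{Symplectic invariants of some families of Lagrangian $T^3$-fibrations}, J. Symplectic Geom. \textbf{2} (2004), 279--308.

\bibitem{CBM} R. Casta\~no-Bernard and D. Matessi, \emph{Lagrangian 3-torus fibrations}, J. Differential Geom. \textbf{81} (2009), 483--573.

\bibitem{EfM} K. Efstathiou and N. Martynchuk, \emph{Monodromy of Hamiltonian systems with complexity 1 torus actions}, J. Geom. Phys. \textbf{115} (2017), 104--115.

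\bibitem{EM} J.D. Evans and M. Mauri, \emph{Constructing local models for Lagrangian torus fibrations}, Ann. H. Lebesgue \textbf{4} (2021), 537--570.

\bibitem{Geiges} H. Geiges, \emph{An introduction to contact topology}, Cambridge University Press, 2008.

\bibitem{Gross} M. Gross, \emph{Topological mirror symmetry}, Invent. Math. \textbf{144} (2001), 75--137.

\bibitem{Joyce} D. Joyce, \emph{Singularities of special Lagrangian fibrations and the SYZ conjecture}, Comm. Anal. Geom. \textbf{11} (2003), 859--907.

\bibitem{Lerman} E. Lerman, \emph{Symplectic cuts}, Math. Res. Lett. \textbf{2} (1995), 247--258.

\bibitem{MBE} N. Martynchuk, H.W. Broer, and K. Efstathiou, \emph{Hamiltonian monodromy and Morse theory}, Comm. Math. Phys. \textbf{375} (2020), 1373--1392.

\bibitem{Ruan} W.-D. Ruan, \emph{Lagrangian torus fibration of quintic Calabi-Yau hypersurfaces II: Technical results on gradient flow construction}, J. Symplectic Geom. \textbf{1} (2002), 435--521.

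\bibitem{SYZ} A. Strominger, S.-T. Yau, and E. Zaslow, \emph{Mirror symmetry is $T$-duality}, Nuclear Phys. B \textbf{479} (1996), 243--259.

\bibitem{VuNgoc} S. V\~u Ng\d{o}c, \emph{On semi-global invariants for focus-focus singularities}, Topology \textbf{42} (2003), 365--380.

\bibitem{Weinstein} A. Weinstein, \emph{Contact surgery and symplectic handlebodies}, Hokkaido Math. J. \textbf{20} (1991), 241--251.

\end{thebibliography}

\end{document}
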